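# Critical Gaussian multiplicative chaos without regularity assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct critical Gaussian multiplicative chaos for every covariance of the form $\log(1/|x-y|)+O(1)$. No continuity, smoothness or decomposition into scales is assumed. The remainder may be unbounded, up to a threshold given by the Dvoretzky–Erdős integral test, and the underlying space may be any compact Ahlfors regular metric space. All Gaussian approximations satisfying natural covariance conditions give the same limit, throughout the near-critical window. The main tool is a ballot theorem for Gaussian sequences without Markov structure, proved by log-concavity.

## 1. Introduction

### 1.1. Previous results

Robert and Vargas [RV], extending Kahane [K], consider a positive definite function
$$F(x)=\lambda^2\log^+(R/|x|)+g(x)$$
on $\mathbb R^d$, with $g$ bounded and continuous and $\lambda^2\ne2d$. They prove that the exponentials of the Gaussian fields with mollified covariance $\theta^\varepsilon*F$ converge in law, to a limit independent of $\theta$. The limit is zero if $\lambda^2>2d$.

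For $\lambda^2<2d$, Shamov [S] and Berestycki [B] obtained convergence in probability. Shamov's theorem allows general approximations and needs no regularity of the kernel.

The theory at the critical value $\lambda^2=2d$ is more restricted.

* Duplantier, Rhodes, Sheffield and Vargas [DRSV1, DRSV2] constructed the critical measure for $\star$-scale invariant kernels.
* Junnila and Saksman [JS] proved a general uniqueness theorem. It assumes that one approximation is already known to converge to a non-atomic limit.
* Junnila, Saksman and Webb [JSW] extended existence to kernels $\log(1/|x-y|)+g(x,y)$ with $g\in H^{d+\epsilon}_{\rm loc}$. In this class the measure is also obtained from the derivative normalisation and as a limit of subcritical measures; see [Po1, APS, Po2, L1].
* Lacoin [L2] treated singular reference measures of full dimension, under the same kind of hypothesis on the kernel. He also treated explicit time-changed $\star$-scale invariant kernels, and identified the Dvoretzky–Erdős test as the threshold for degeneracy.

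These existence proofs rely on a decomposition of the field into independent scales. The Sobolev hypothesis serves to produce such a decomposition. To my knowledge, existence at criticality was not known for general continuous $g$, even in the stationary setting of [RV].

### 1.2. New results

A **gauge** is a continuous, nondecreasing, concave function $\rho:[0,\infty)\to[1,\infty)$ with
$$\int_1^\infty\rho(s)s^{-3/2}\,ds<\infty .$$
A gauge may be constant, or may grow like $\sqrt s/(\log s)^a$ with $a>1$.

Let $T$ be a compact metric space, with distance written $|x-y|$, and let $\sigma$ be a finite Borel measure on $T$. Fix a real number $d>0$ and put
$$\ell(x,y)=\log^+\frac1{|x-y|},\qquad\gamma_c=\sqrt{2d}.$$
Let $K$ be a symmetric positive semidefinite Borel kernel. We assume that, for some gauge $\rho$,

* **(V)** $|\log\sigma(B(x,e^{-s}))+ds|\le\rho(s)$ for all $x\in T$ and $s\ge0$, where balls are closed;
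* **(K)** $|K-\ell|\le\rho(\ell)$ off the diagonal.

Let $X=(X(\phi))$ be the centred Gaussian process, indexed by bounded Borel functions, with covariance $\iint K(x,y)\phi(x)\phi'(y)\,\sigma(dx)\sigma(dy)$.

An **approximation** consists of numbers $t_n\to\infty$ and jointly measurable centred Gaussian fields $(X_n(x))_{x\in T}$ whose covariances $K_n$ satisfy

* **(A1)** $|K_n-\ell\wedge t_n|\le\rho(\ell\wedge t_n)$ on $T^2$, for some gauge $\rho$ independent of $n$;
* **(A2)** $K_n\to K$ in $\sigma\otimes\sigma$-measure.

It is **coupled** if, in addition, $X_n(\phi):=\int\phi X_n\,d\sigma\to X(\phi)$ in probability for every bounded Borel $\phi$. With $\mathcal N$ a standard normal variable, define
$$M_n^\gamma(dx)=e^{\gamma X_n(x)-\frac{\gamma^2}2K_n(x,x)}\sigma(dx),\qquad p(t,\kappa)=2\,\mathbb E\big[(\kappa+\mathcal N/\sqrt t)_+\big].$$

**Theorem 1.** *Assume (V) and (K). There is a finite random measure $D$ on $T$, measurable with respect to $X$, with the following properties.*

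1. *For every approximation, every sequence $\gamma_n\to\gamma_c$ with $\sup_n(\gamma_n-\gamma_c)\sqrt{t_n}<\infty$, and every bounded Borel $f$,*
$$\frac{M_n^{\gamma_n}(f)}{p(t_n,\gamma_c-\gamma_n)}\longrightarrow D(f)$$
*in law. If the approximation is coupled, the convergence holds in probability.*
2. *Almost surely $D$ has no atoms. If $\sigma(E)>0$, then $D(E)>0$ almost surely.*

The three usual constructions of critical chaos follow.

**Corollary 2.** *For every coupled approximation and bounded Borel $f$, in probability,*
$$\sqrt{\pi t_n/2}\;M_n^{\gamma_c}(f)\to D(f),\qquad\int f(x)\big(\gamma_cK_n(x,x)-X_n(x)\big)M_n^{\gamma_c}(dx)\to D(f).$$
*If the subcritical limits $M^\gamma(f)=\lim_nM_n^\gamma(f)$ exist in probability, then $M^\gamma(f)/(\gamma_c-\gamma)\to2D(f)$ in probability as $\gamma\uparrow\gamma_c$.*

In particular we settle the case excluded in [RV], and drop the continuity of $g$. Write $\theta^\varepsilon=\varepsilon^{-d}\theta(\cdot/\varepsilon)$.

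**Corollary 3.** *(a) Let $F(x)=2d\log^+(R/|x|)+g(x)$ be positive definite on $\mathbb R^d$, with $g$ bounded and Borel. Let $\theta$ be continuous and positive definite, with $\int\theta=1$ and $|\theta(x)|\le C(1+|x|)^{-d-\delta}$ for some $\delta>0$. If $X_\varepsilon$ has covariance $\theta^\varepsilon*F$, then*
$$\sqrt{\log(1/\varepsilon)}\;e^{X_\varepsilon(x)-\frac12\mathbb EX_\varepsilon(x)^2}dx$$
*converges in law to a non-atomic random measure with full support, whose law does not depend on $\theta$.*

*(b) Let $X$ have covariance $\log(1/|x-y|)+g(x,y)$ on an open subset of $\mathbb R^d$, with $g$ locally bounded and Borel. Let $\theta$ be bounded and compactly supported, with $\int\theta=1$. On every closed cube in the domain, Theorem 1 and Corollary 2 apply to $\theta^\varepsilon*X$, with $t=\log(1/\varepsilon)$ and convergence in probability.*

Theorem 1 also covers fractals of non-integer dimension. The integral condition on $\rho$ is sharp in the sense of Proposition 13. We do not treat fixed $\gamma>\gamma_c$.

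### 1.3. Method

We use a truncated second moment, as in [B], with the two-step truncation of [L2]. We identify limits through Cameron–Martin shifts, in the spirit of [S], and use Gaussian interpolation as in [K, RV]. For branching random walks, the near-critical window was studied by Pain [Pa].

The difficulty is that the averages of the field around a point do not form a random walk. Kahane's inequality determines barrier probabilities for these averages only up to constant factors. The key observation, Lemma 6, is that log-concavity turns such bounds into entropic repulsion. Interpolation then gives exact asymptotics.

## 2. Preliminaries

We use two standard facts about Gaussian vectors.

* **Tilting.** If $(U,\zeta)$ is jointly Gaussian, weighting the measure by $e^\zeta/\mathbb Ee^\zeta$ shifts $U$ by $\operatorname{Cov}(U,\zeta)$.
* **Prékopa's theorem** [Pr]. If $U$ is Gaussian and $F\ge0$ is jointly log-concave, then $s\mapsto\mathbb EF(U,s)$ is log-concave. By finite-dimensional approximation, this also applies to barrier events for Brownian motion.

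A gauge $h$ is subadditive and satisfies $h(cs)\le ch(s)$ for $c\ge1$. Also $h(s)=o(\sqrt s)$, because $\int_s^\infty h(v)v^{-3/2}dv\ge2h(s)/\sqrt s$. Moreover,
$$\text{there is a gauge $\tilde h$ with $\tilde h(s)/h(s)\to\infty$ as $s\to\infty$.}\tag{1}$$
Indeed, $h_L(s)=\min\{h(s),sh(L)/L\}$ is concave and equals $h$ on $[L,\infty)$, and $\int_1^\infty h_L(s)s^{-3/2}ds\to0$ as $L\to\infty$. Take $\tilde h=1+\sum_jh_{L_j}$ with $L_j$ increasing fast enough.

Fix $A\ge1$; all constants may depend on $A$. Call $(t,\kappa)$ **admissible** if $t\ge1$, $|\kappa|\le1/2$ and $\kappa\sqrt t\ge-A$. For admissible pairs,
$$p(t,\kappa)\asymp\kappa_++t^{-1/2}.$$
Since $|p(t,\kappa)-p(t',\kappa)|\le2|t^{-1/2}-t'^{-1/2}|$, a bounded change of $t$ multiplies $p$ by $1+o(1)$ as $t\to\infty$.

Let $B$ be a standard Brownian motion and $B^\kappa_s=B_s-\kappa s$. With $\varphi,\Phi$ the normal density and distribution function, $\max_{[0,t]}B^\kappa$ has density
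$$\frac2{\sqrt t}\,\varphi\Big(\kappa\sqrt t+\frac a{\sqrt t}\Big)+2\kappa e^{-2a\kappa}\,\Phi\Big(\kappa\sqrt t-\frac a{\sqrt t}\Big),\qquad a\ge0 .$$
At $a=0$ this equals $p(t,\kappa)$. Hence, for admissible pairs and $a\ge0$,
$$\frac{\mathbb P(\max_{[0,t]}B^\kappa\le a)}{p(t,\kappa)}\le Ca,\quad\text{and this ratio tends to $a$ as }t\to\infty,\ \kappa\to0.\tag{2}$$

For $\kappa=0$, estimates of the following kind are classical; see [U].

**Lemma 4.** *For every gauge $h$ there are $a_0,c,C>0$ such that, for all admissible $(t,\kappa)$ and $a\ge0$,*
$$\mathbb P(B^\kappa\le a_0-h\text{ on }[0,t])\ge c\,p(t,\kappa),\qquad\mathbb P(B^\kappa\le a+h\text{ on }[0,t])\le C(1+a)^2p(t,\kappa).$$

*Proof.* Let $R$ be a three-dimensional Bessel process started from $1$. Then $1/R$ is a supermartingale and $\mathbb ER_s^{-1}\le Cs^{-1/2}$, so
$$\mathbb P\Big(\inf_{s\ge2^j}R_s\le h(2^{j+1})\Big)\le Ch(2^{j+1})2^{-j/2}.$$
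This is summable in $j$. Thus for some $a_0$ the event $E=\{1-R\le a_0-h\text{ on }[0,\infty)\}$ has probability at least $3/4$. For a suitable $C$, so does the event $\{R_t\le C\sqrt t\}$, for every $t\ge1$.

By Girsanov's theorem and the Doob transform relating $R$ to killed Brownian motion, the first probability in the lemma is at least
$$\mathbb E\big[R_t^{-1}e^{\kappa(R_t-1)-\kappa^2t/2};E\big].$$
If $|\kappa|\sqrt t\le A$, this is at least $ct^{-1/2}$, as required.

If $\kappa\sqrt t>A$, the case just proved gives probability at least $c\kappa$ for the constraint on $[0,\kappa^{-2}]$. Choose $C_1$ with $h(s)\le C_1\sqrt s$ for $s\ge1$. By scaling, the event $\{B^\kappa_s\le-C_1\sqrt s\text{ for all }s\ge\kappa^{-2}\}$ has a positive probability independent of $\kappa$. The two events are positively correlated by Slepian's inequality. This proves the lower bound.

Finally, $P(b)=\mathbb P(B^\kappa\le b\text{ on }[0,t])$ is log-concave in the function $b$. Therefore
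$$P(a+h)\,P(a_0-h)\le P\big((a+a_0)/2\big)^2,$$
and the upper bound follows from (2) and the lower bound. ∎

## 3. A ballot theorem for Gaussian arrays

An **array** is a Gaussian vector $U=(U_{i,k})$, with $1\le i\le J$, $J\in\{1,2\}$ and $1\le k\le N_i$, together with a number $\kappa$ such that each $(N_i,\kappa)$ is admissible. For a gauge $h$ and $\Lambda\ge0$, write $U\in\mathcal C(h,\Lambda)$ if, for all indices,
$$|\mathbb EU_{i,k}+\kappa k|\le h(k),\qquad|\operatorname{Cov}(U_{i,k},U_{i,l})-k\wedge l|\le h(k\wedge l),\qquad|\operatorname{Cov}(U_{1,k},U_{2,l})|\le\Lambda .$$
Put
$$\Sigma_m=\sum_i\sum_{k>m}e^{U_{i,k}},\qquad\Sigma=\Sigma_0,\qquad\mathbf p=\prod_ip(N_i,\kappa),\qquad\Psi(U)=\frac{\mathbb Ee^{-\Sigma}}{\mathbf p}.$$
The weight $e^{-\Sigma}$ is a soft version of the event that all entries are negative.

Suppose the mean and covariance of a Gaussian vector $(U_\alpha)$ depend affinely on $s$, with derivatives $\dot m$ and $\dot C$. Gaussian integration by parts gives
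$$\frac d{ds}\mathbb Ee^{-\Sigma}=\mathbb E\Big[e^{-\Sigma}\Big(\tfrac12\sum_{\alpha,\alpha'}\dot C_{\alpha\alpha'}e^{U_\alpha+U_{\alpha'}}-\sum_\alpha\big(\dot m_\alpha+\tfrac12\dot C_{\alpha\alpha}\big)e^{U_\alpha}\Big)\Big].\tag{3}$$
This contains **Kahane's inequality**: if the covariances increase entrywise while each $\mathbb Ee^{U_\alpha}$ stays fixed, then $\mathbb Ee^{-\Sigma}$ does not decrease.

Below, $B^{i,\kappa}$ are independent copies of $B^\kappa$.

**Lemma 5.** *Let $U\in\mathcal C(h,\Lambda)$.*

*(a) For $a\ge0$ and integers $m\ge0$, we have $\mathbb E\exp(-e^{-a}\Sigma_m)\le C_h(1+a+m+\Lambda)^5\,\mathbf p$.*

*(b) We have $\Psi(U)\ge c_{h,\Lambda}>0$.*

*Proof.* Let $G$ be an independent centred Gaussian variable of variance $\Lambda$.

(a) Put $w_k=k+h(k)$ and $V_{i,k}=G+B^{i,\kappa}_{w_k}+\eta_{i,k}$, where the constants $\eta_{i,k}$ are chosen so that $\mathbb Ee^{V_{i,k}}=\mathbb Ee^{U_{i,k}}$. Then $|\eta_{i,k}|\le3h(k)+\Lambda$, and $V$ has larger covariances than $U$. Let $\mathcal E_{i,k}$ be independent standard exponential variables. By Kahane's inequality, the expectation in (a) is at most
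$$\mathbb P\big(V_{i,k}\le a+\log\mathcal E_{i,k}\text{ for all }i\text{ and }m<k\le N_i\big).\tag{4}$$

Put $\tilde B^i_s=B^{i,\kappa}_{w_m+s}-B^{i,\kappa}_{w_m}$ and $s_k=w_k-w_m\ge k-m$. Define
$$\Xi=a+|G|+\Lambda+3h(m)+\sum_i|B^{i,\kappa}_{w_m}|+\sup_{i,\,k>m}\big(\log\mathcal E_{i,k}-(k-m)^{1/3}\big)_+ .$$
Then $\Xi$ is independent of the $\tilde B^i$, and $\|\Xi\|_4\le C(1+a+m+\Lambda)$. On the event in (4),
$$\tilde B^i_{s_k}\le\Xi+3h(s_k)+s_k^{1/3}\qquad(m\le k\le N_i).$$
By concavity, the linear interpolation of these values obeys the same bound at intermediate times.

The bridges of $\tilde B^i$ over the intervals $[s_k,s_{k+1}]$ have length at most $1+h(1)$ and are independent of the event in (4). With probability at least $c_h>0$, each is bounded above by $1+s_k^{1/3}$. Hence (4) is at most
$$c_h^{-1}\,\mathbb P\big(\tilde B^i_s\le\Xi+1+3h(s)+2s^{1/3}\text{ for all }i\text{ and }0\le s\le N_i-m\big).$$
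By Lemma 4, applied conditionally on $\Xi$, this is at most
$$C\,\mathbb E(1+\Xi)^4\prod_ip\big((N_i-m)\vee1,\kappa\big).$$
Now use $p((N-m)\vee1,\kappa)\le C\sqrt{1+m}\;p(N,\kappa)$.

(b) Choose $k_0$ such that $v_k=k-h(k)-\Lambda$ is increasing and at least $k/2$ for $k>k_0$. For these $k$, put
$$V_{i,k}=(-1)^iG+B^{i,\kappa}_{v_k}+\eta_{i,k},$$
again matching exponential moments. Now $V$ has smaller covariances than $U$, and $|\eta_{i,k}|\le6h(v_k)+\Lambda$.

Apply Lemma 4 with the gauge $6h(s)+s^{1/3}$, and require $|G|\le1$. With probability at least $c\,\mathbf p$, we have $V_{i,k}\le C-v_k^{1/3}$ for all $i$ and $k>k_0$. Kahane's inequality gives $\mathbb Ee^{-\Sigma_{k_0}}\ge c\,\mathbf p$.

For $k\le k_0$, tilting by $U_{i,k}$ shifts all entries by a bounded amount. So (a) gives $\mathbb E[e^{U_{i,k}}e^{-\Sigma_{k_0}}]\le C\mathbf p$. Thus $\Sigma-\Sigma_{k_0}$ has bounded mean under the probability measure with density proportional to $e^{-\Sigma_{k_0}}$. Jensen's inequality gives $\mathbb Ee^{-\Sigma}\ge e^{-C}\,\mathbb Ee^{-\Sigma_{k_0}}$. ∎

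**Lemma 6.** *For every $h,\Lambda$ there are a constant $C$ and a sequence $\delta_r\to0$ such that the following hold for $U,U'\in\mathcal C(h,\Lambda)$.*

*(a) (Repulsion.)* $\displaystyle\mathbb E\Big[e^{-\Sigma}\sum_{i,\,k>r}h(k)e^{U_{i,k}}\Big]\le\delta_r\,\mathbb Ee^{-\Sigma}$.

*(b) (Locality.) Suppose $U$ and $U'$ have the same $J,N_i,\kappa$, and that the means and covariances of their entries with $k\le r$ differ by at most $\epsilon$. Then $|\Psi(U)-\Psi(U')|\le C\epsilon+\delta_r$.*

*Proof.* (a) Let $F(s)$ be the value of $\log\Psi$ at the array $(U_{i,k}+sh(k)\mathbf 1_{k>r})$. A sum of exponentials of affine functions is convex, so $F$ is concave by Prékopa's theorem.

Take $\tilde h$ from (1) and put $s_r=\inf_{k>r}\tilde h(k)/h(k)$, so that $s_r\to\infty$. For $0\le s\le s_r$ the shifted array lies in $\mathcal C(h+\tilde h,\Lambda)$. By Lemma 5, $|F|\le C$ on $[0,s_r]$, with $C$ independent of $r$ and $U$. Concavity gives
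$$-F'(0)\le\frac{F(0)-F(s_r)}{s_r}\le\frac{2C}{s_r},$$
which is (a).

(b) Interpolate the means and covariances linearly. The interpolating arrays stay in $\mathcal C(h,\Lambda)$. For $\alpha=(i,k)$ put $\omega_\alpha=\epsilon+2(1+\Lambda)h(k)\mathbf 1_{k>r}$. Then $|\dot m_\alpha|\le\omega_\alpha$ and $|\dot C_{\alpha\alpha'}|\le\omega_\alpha+\omega_{\alpha'}$. So the absolute value of (3) is at most
$$\mathbb E\Big[(2+\Sigma)e^{-\Sigma}\sum_\alpha\omega_\alpha e^{U_\alpha}\Big]\le8\epsilon\,\mathbb Ee^{-\Sigma/4}+4(1+\Lambda)\,\mathbb E\Big[e^{-\Sigma/2}\sum_{i,\,k>r}h(k)e^{U_{i,k}}\Big].$$
Here we used $(2+\Sigma)e^{-\Sigma}\le2e^{-\Sigma/2}$ and $\Sigma\le4e^{\Sigma/4}$.

The first term is at most $C\epsilon\,\mathbf p$ by Lemma 5(a). For the second, apply part (a) and Lemma 5(a) to the array shifted by $-\log2$, which lies in $\mathcal C(h+1,\Lambda)$. Enlarging $\delta_r$ gives (b). ∎

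Locality will let us replace the tail of an array by a random walk, so we treat that case first.

**Lemma 7.** *For $a\in\mathbb R$ and admissible $(N,\kappa)$, let*
$$\psi_{N,\kappa}(a)=p(N,\kappa)^{-1}\,\mathbb E\exp\Big(-\sum_{k=1}^Ne^{a+B^\kappa_k}\Big).$$
*Then $\psi_{N,\kappa}(a)\le C(1+|a|)^5$, and $\psi_{N,\kappa}(a)$ has a limit $\psi(a)$ as $N\to\infty$ and $\kappa\to0$.*

*Proof.* The bound follows from Lemma 5(a). Fix $a$, and write $S=a+B^\kappa$, $p=p(N,\kappa)$ and $\Pi_r=\exp(-\sum_{k=1}^re^{S_k})$. By Lemma 5, $\mathbb E\Pi_N\asymp p$. For $r<N$ put
$$I(\lambda)=\mathbb E\big[\Pi_r;\ S_s\le\lambda s^{1/4}\text{ for all }s\in[r,N]\big].$$
In this proof, $o(1)$ refers to $r\to\infty$, uniformly in $N>r$ and $\kappa$. We claim that
$$(1-o(1))\,I(-1)\le\mathbb E\Pi_N\le(1+o(1))\,I(1).\tag{5}$$

The left inequality holds because $\sum_{k>r}e^{-k^{1/4}}=o(1)$. For the right one, weight the measure by $\Pi_N/\mathbb E\Pi_N$. By Lemma 6(a), with probability $1-o(1)$ we have $S_k\le0$ for all integers $k\in[r,N]$. The weight does not affect the bridges between integer times. With probability $1-o(1)$, the bridge over $[k,k+1]$ is at most $k^{1/4}$ for every $k\ge r$. Since $\Pi_N\le\Pi_r$, this proves (5).

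Put $\lambda_r=r^{1/12}$, so that $\lambda_rs^{1/4}\le s^{1/3}$ for $s\ge r$. Lemma 4 with the gauge $1+2s^{1/3}$ gives $I(-\lambda_r)\ge cp$ for large $r$, while (5) gives $I(-1)\le Cp$. Since $I$ is nondecreasing and log-concave,
$$0\le\log\frac{I(1)}{I(-1)}\le\frac2{\lambda_r-1}\log\frac{I(-1)}{I(-\lambda_r)}=o(1).$$
Hence $\psi_{N,\kappa}(a)=I(0)/p+o(1)$.

Now fix $r$ and let $N\to\infty$, $\kappa\to0$. By the Markov property, (2) and dominated convergence, $I(0)/p$ tends to $\mathbb E[\Pi_r\,(-S_r)_+]$, computed with $\kappa=0$. Thus $\psi_{N,\kappa}(a)$ satisfies the Cauchy criterion. ∎

**Proposition 8 (ballot theorem).** *Let $U^n\in\mathcal C(h,\Lambda)$ have a fixed number of rows, with $\min_iN_i\to\infty$ and $\kappa\to0$. Suppose each mean and each covariance converges. Then $\Psi(U^n)$ converges, and its limit depends only on the limiting means and covariances.*

*Proof.* Let $U^\infty$ be a Gaussian family with the limiting means and covariances, independent of the $B^{i,\kappa}$. Fix $r$. Define an array with the same $N_i$ and $\kappa$ as $U^n$ by
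$$V^{n,r}_{i,k}=U^\infty_{i,k\wedge r}+B^{i,\kappa}_{(k-r)_+}.$$
Once $|\kappa|r\le1$, this array lies in $\mathcal C(h+1,\Lambda)$. By Lemma 6(b),
$$\limsup_n|\Psi(U^n)-\Psi(V^{n,r})|\le\delta_r .$$
Conditioning on $U^\infty$ and using Lemma 7 with dominated convergence gives
$$\Psi(V^{n,r})\longrightarrow L_r:=\mathbb E\Big[\exp\Big(-\sum_{i,\,k\le r}e^{U^\infty_{i,k}}\Big)\prod_i\psi(U^\infty_{i,r})\Big].$$
Letting $r\to\infty$ shows that $\lim_n\Psi(U^n)$ exists and equals $\lim_rL_r$. ∎

## 4. Proof of Theorem 1

### 4.1. Normalisation and cell averages

Multiply all fields by $\gamma_c$ and each $t_n$ by $2d$, keeping the same notation. Put
$$u=2d\,\ell,\qquad\beta_n=\gamma_n/\gamma_c=1-\kappa_n,\qquad N_n=\lfloor t_n\rfloor .$$
After discarding finitely many $n$, all pairs $(N_n,\kappa_n)$ are admissible for some $A$. Since $p(2dt,\kappa)=p(t,\gamma_c\kappa)/\gamma_c$, it suffices to prove the theorem for
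$$\mu_n(dx)=p(N_n,\kappa_n)^{-1}e^{\beta_nX_n(x)-\beta_n^2K_n(x,x)/2}\,\sigma(dx).$$
This changes the limit only by the factor $\gamma_c$.

Enlarge $\rho$ so that it serves in (V), (K) and (A1), and so that $\rho(s)\ge\log(2+s)$. Then
$$\sigma\{y:u(x,y)\ge s\}=e^{-s/2+O(\rho(s))}.\tag{6}$$
In particular $\sigma$ has no atoms, and $\sup_x\int u(x,y)^2\sigma(dy)<\infty$.

Say that a kernel $H$ has **type** $\tau\in[1,\infty]$ if
$$H=u\wedge\tau+O(\rho(u\wedge\tau)).$$
For $\tau=\infty$ this is required only off the diagonal. Implied constants will always be uniform in the points and in the indices. Thus $K$ has type $\infty$ and $K_n$ has type $t_n$. Such kernels are bounded by $C(1+u)$, so for them convergence in measure implies convergence in $L^2(\sigma\otimes\sigma)$.

For each $k\ge1$ fix a maximal $\varepsilon_k$-separated subset of $T$, where $\varepsilon_k=e^{-k/(2d)}$. Let $\mathcal P_k$ be its Voronoi partition, with ties broken by an ordering. Let $Q_k(x)$ be the cell containing $x$. Each cell has diameter at most $2\varepsilon_k$ and contains a ball of radius $\varepsilon_k/3$. Hence
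$$\sigma(Q_k(x))\ge e^{-k/2-C\rho(k)},\qquad\#\mathcal P_k\le e^{k/2+C\rho(k)}.\tag{7}$$

**Lemma 9.** *If $H$ has type $\tau$, then averaging one variable over the cells of $\mathcal P_k$ gives a kernel of type $\tau\wedge k$.*

*Proof.* Fix $x,y$ and put $m=u(x,y)\wedge\tau\wedge k$. For $z\in Q_k(x)$, the triangle inequality gives
$$|u(z,y)\wedge k-u(x,y)\wedge k|\le c_0:=2d\log3 .$$
Put $j(z)=(u(z,y)\wedge\tau-k)_+$. Then $|u(z,y)\wedge\tau-m|\le c_0+j(z)$. By subadditivity of $\rho$,
$$|H(z,y)-m|\le C\big(\rho(m)+j(z)\big).$$
If $j$ is not identically zero on $Q_k(x)$, then $m\ge k-c_0$. In that case (6) and (7) bound the average of $j$ by
$$\int_0^\infty\min\big\{1,e^{-s/2+C\rho(s)+C\rho(k)}\big\}\,ds\le C'\rho(k)\le C''\rho(m).\qquad∎$$

Define the **cell approximation** by
$$\bar X_k(x)=X(\mathbf 1_{Q_k(x)})/\sigma(Q_k(x)),\qquad t_k=k,\qquad\beta_k=1,$$
and write $\bar\mu_k$ for the corresponding measures. The operators of averaging over $\mathcal P_k$ are contractions of $L^2(\sigma)$. They converge strongly to the identity, because the mesh tends to zero. Together with Lemma 9, this shows that the cross-covariance of $\bar X_k$ and $\bar X_l$ has type $k\wedge l$ and tends to $K$ in $L^2$ as $k,l\to\infty$. Also $\bar X_k(\phi)\to X(\phi)$ in $L^2$. So $(\bar X_k)$ is a coupled approximation.

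In §4.2 and §4.3, $(X_n)$ denotes either the given approximation or the cell approximation. All parameters are chosen to work for both. We often omit the index $n$.

### 4.2. Truncation

For $1\le k\le N$, let $Y_k(x)$ be the average of $X_n$ over $Q_k(x)$. By Lemma 9,
$$\operatorname{Cov}(X_n(x),Y_k(x))=k+O(\rho(k)),\qquad\operatorname{Cov}(Y_k(x),Y_l(x))=k\wedge l+O(\rho(k\wedge l)).$$
Let $h=L\rho$. The constant $L$ is taken large in terms of the constants in (6), (7) and the type estimates. For $q\ge0$ and $r\in\mathbb N\cup\{\infty\}$, put
$$b_k=\begin{cases}q+h(k),&k\le r,\\-h(k),&k>r,\end{cases}\qquad W_n(x)=\exp\Big(-\sum_{k=1}^Ne^{Y_k(x)-k-b_k}\Big).$$
Tilting by $\beta X_n(x)$ gives
$$\mathbb E[W_n(x)\mu_n(dx)]=\Psi(U^x)\,\sigma(dx),\qquad U^x_k=Y_k(x)+\beta\operatorname{Cov}(X_n(x),Y_k(x))-k-b_k .\tag{8}$$
The one-row array $U^x$ lies in $\mathcal C(q+C\rho,0)$, with $C$ independent of $n,x,q,r$.

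**Lemma 10.** *For every $\eta>0$ there are finite $q,r$ and constants $c_\eta,C_\eta>0$ such that, for all $n$,*
$$\mathbb E[\mu_n(1-W_n)\wedge1]\le\eta,\qquad c_\eta\,\sigma\le\mathbb E[W_n\mu_n]\le C_\eta\,\sigma .$$

*Proof.* The second assertion follows from (8) and Lemma 5.

For the first, let $W^\infty$ be the weight with $r=\infty$. Put
$$\Delta=\sum_{k\le N}\sum_{Q\in\mathcal P_k}e^{Y_k(Q)-k-q-h(k)},$$
where $Y_k(Q)$ is the value of $Y_k$ on $Q$. By (7), for $L$ large,
$$\mathbb E\Delta\le e^{-q}\sum_ke^{C\rho(k)-h(k)}\le Ce^{-q}.$$
We have $W^\infty\ge e^{-\Delta}$ everywhere. So on the event $\{\Delta\le e^{-q/2}\}$ we have $1-W^\infty\le2e^{-q/2}W^\infty$. Lemma 5(a) with $a=q$ gives $\mathbb E\mu_n(W^\infty)\le C(1+q)^5$. Therefore
$$\mathbb E[\mu_n(1-W^\infty)\wedge1]\le C(1+q)^5e^{-q/2}.$$
Fix $q$ so that this is at most $\eta/2$.

We have $W_n\le W^\infty$, and the corresponding arrays in (8) agree for $k\le r$. By Lemma 6(b), $\mathbb E\mu_n(W^\infty-W_n)\le\delta_r\,\sigma(T)$. This is at most $\eta/2$ for large $r$. ∎

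### 4.3. Moments of the truncated measure

Fix finite $q,r$. We consider pairs $(X_n,X_n')$ of two kinds:

* $X_n'=X_n$;
* $(X_n,X_n')=(\bar X_{k_n},\bar X_{l_n})$, with $k_n\le l_n$ and $k_n\to\infty$.

Primes denote objects built from $X_n'$. In both cases the two fields use the same $\beta$, and $t\le t'$. Their cross-covariance $H_n$ has type $t$ and tends to $K$ in $L^2$. Define $\Gamma_n$ by
$$\mathbb E\big[W_n(x)\mu_n(dx)\,W_n'(y)\mu_n'(dy)\big]=\Gamma_n(x,y)\,\sigma(dx)\sigma(dy).$$

**Lemma 11.** *There is an integrable function $\bar\Gamma$ with $\Gamma_n\le\bar\Gamma$ for all $n$. Moreover $\Gamma_n$ converges in $L^1(\sigma\otimes\sigma)$ to a function $\Gamma$ that does not depend on the pair.*

*Proof. Domination.* Fix $x\ne y$ and put
$$m=\max\{1,\lfloor u(x,y)\wedge t\rfloor\},\qquad\zeta=X_n(x)+X_n'(y)-Y_m(x).$$
In $W_n(x)W_n'(y)$, keep the factors with $k>m$ and the $m$-th factor of $W_n(x)$. Bound the latter using $\exp(-e^z)\le e^{-\beta z}$, which holds for $\beta\in[1/2,3/2]$. Tilting by $\beta\zeta$ gives
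$$\Gamma_n(x,y)\le\exp\Big(\beta(m+b_m)+\frac{\beta^2}2\big[\operatorname{Var}\zeta-K_n(x,x)-K_n'(y,y)\big]\Big)\,\frac{\mathbb Ee^{-\Sigma_m}}{\mathbf p}.\tag{9}$$
Here $\Sigma_m$ refers to the array with rows $Y_k(x)-k-b_k$ and $Y_k'(y)-k-b_k$, shifted by the tilt.

By Lemma 9, each of
$$H_n(x,y),\quad\operatorname{Cov}(X_n(x),Y_m(x)),\quad\operatorname{Cov}(X_n'(y),Y_m(x)),\quad\operatorname{Var}Y_m(x)$$
equals $m+O(\rho(m))$. So the square bracket in (9) equals
$$2m-2m-2m+m+O(\rho(m))=-m+O(\rho(m)).$$
Lemma 9 also shows that both $\operatorname{Cov}(\zeta,Y_k(x))$ and $\operatorname{Cov}(\zeta,Y_k'(y))$ equal
$$k+k\wedge m-k\wedge m+O(\rho(k))=k+O(\rho(k)),$$
and that $|\operatorname{Cov}(Y_k(x),Y_l'(y))|\le Cm$. Hence the array in (9) lies in $\mathcal C(q+C\rho,Cm)$.

Now use Lemma 5(a), the inequality $\beta-\beta^2/2\le1/2$, and the bound $\beta b_m\le-h(m)/2$ for $m>r$. We obtain
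$$\Gamma_n(x,y)\le g_m:=C'm^5\exp\big(m/2+C\rho(m)-h(m)/2\big).$$
Here $C'$ depends on $q,r,L$, but $C$ does not. Put $\bar\Gamma=\sum_{m\ge1}g_m\mathbf 1_{\{u\ge m-1\}}$. By (6) and $\rho(m)\ge\log(2+m)$, this is integrable when $L$ is large.

*Convergence.* Tilting instead by $\beta(X_n(x)+X_n'(y))$ gives
$$\Gamma_n(x,y)=e^{\beta^2H_n(x,y)}\,\Psi(U^{n,x,y}),$$
where $U^{n,x,y}$ has the same two rows, shifted by this tilt. For fixed $x\ne y$, every covariance between a variable at $x$ and a variable at $y$ is bounded by $C(1+u(x,y))$. So these arrays lie in a class that depends on $(x,y)$ but not on $n$.

Their means and covariances are expressed through $\beta$, the $b_k$, and averages of $K_n,K_n',H_n$ over cells in one or both variables. There are countably many cells, and the three kernels converge to $K$ in $L^2$. Hence every subsequence has a further subsequence along which, for almost every $(x,y)$, all these averages and $H_n(x,y)$ converge to the corresponding quantities for $K$.

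By Proposition 8, $\Gamma_n(x,y)$ then converges to a value determined by those quantities and $(b_k)$. Dominated convergence finishes the proof. ∎

**Lemma 12.** *For bounded Borel $f,\phi$, the expectation $\mathbb E[\mu_n(fW_n)e^{X_n(\phi)}]$ converges. The limit is the same for the given approximation and for the cell approximation.*

*Proof.* Put $K_n\phi(x)=\int K_n(x,y)\phi(y)\,\sigma(dy)$. These functions are uniformly bounded and converge in $L^2$ to $K\phi$. By tilting, the expectation equals
$$e^{\frac12\operatorname{Var}X_n(\phi)}\int f(x)\,e^{\beta K_n\phi(x)}\,\Psi(U^{x,\phi})\,\sigma(dx),$$
where $U_k^{x,\phi}$ is $U^x_k$ plus the average of $K_n\phi$ over $Q_k(x)$. These arrays lie in a single class, so the integrand is bounded by Lemma 5(a). Conclude with Proposition 8 and the subsequence argument of Lemma 11. ∎

### 4.4. Convergence

Fix a Borel function $f$ with $|f|\le1$, and $\eta>0$. Choose $q,r$ by Lemma 10. Let $Z_n=\mu_n(fW_n)$ for the given approximation, and let $\bar Z_k$ be the same quantity for the cell approximation.

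By Lemma 11,
$$\lim_{k,l\to\infty}\mathbb E[\bar Z_k\bar Z_l]=\lim_{n\to\infty}\mathbb EZ_n^2=\iint f(x)f(y)\Gamma(x,y)\,\sigma(dx)\sigma(dy).$$
So $\bar Z_k$ converges in $L^2$ to an $X$-measurable variable $Z$, and $\mathbb EZ_n^2\to\mathbb EZ^2$. Since $\eta$ is arbitrary, Lemma 10 shows that $\bar\mu_k(f)$ is Cauchy in probability. Its limit $D_f$ does not involve the given approximation, and $\mathbb E[|D_f-Z|\wedge1]\le\eta$.

The variables $e^{X(\phi)}$ span a dense subspace of the square integrable functions of $X$. Choose a finite sum $\Theta=\sum_jc_je^{X(\phi_j)}$ with $\|Z-\Theta\|_2\le\eta$, and put $\Theta_n=\sum_jc_je^{X_n(\phi_j)}$.

By Lemma 12, $\mathbb E[Z_n\Theta_n]$ has the same limit as its analogue for the cell approximation. That limit is $\mathbb E[Z\Theta]$, since for the cell approximation both factors converge in $L^2$. Also $\mathbb E\Theta_n^2\to\mathbb E\Theta^2$, because the covariances converge. Thus
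$$\mathbb E(Z_n-\Theta_n)^2\longrightarrow\mathbb E(Z-\Theta)^2\le\eta^2 .$$
Consequently,
$$\limsup_n\mathbb E[|\mu_n(f)-\Theta_n|\wedge1]\le2\eta,\qquad\mathbb E[|D_f-\Theta|\wedge1]\le2\eta .$$
Finally, $\Theta_n\to\Theta$ in law, and in probability if the approximation is coupled. As $\eta$ is arbitrary, $\mu_n(f)\to D_f$ in the same sense.

### 4.5. The limiting measure

Choose a subsequence along which $\bar\mu_k(f)$ converges almost surely for all $f$ in a countable dense subset of $C(T)$ containing $1$. Along it, $\bar\mu_k$ converges weakly to an $X$-measurable finite measure $D$. For each continuous $f$ we have $D(f)=D_f$ almost surely.

**Borel test functions.** Let $O\subset T$ be open. By Lemma 10,
$$\mathbb E[D_{\mathbf 1_O}\wedge1]\le\eta+C_\eta\sigma(O)$$
for every $\eta>0$. By the portmanteau theorem, $D(O)\le D_{\mathbf 1_O}$ almost surely.

Given a Borel $f$ with $|f|\le1$, Lusin's theorem provides a continuous function, also bounded by $1$, that equals $f$ outside an open set $O$ of arbitrarily small measure. Then $|D_f-D(f)|\le4D_{\mathbf 1_O}$. Hence $D_f=D(f)$ almost surely, which proves part 1 of the theorem.

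**No atoms.** Write $W$ for the weight associated with $\bar X_k$, and put $\nu=W\bar\mu_k$. The $\bar\mu_k$-mass of any open ball of radius $\epsilon$ is at most
$$\bar\mu_k(1-W)+\big(\nu\otimes\nu\{|x-y|<2\epsilon\}\big)^{1/2}.$$
Let $\alpha$ be the mass of the largest atom of $D$. The portmanteau theorem, Fatou's lemma and Lemmas 10 and 11 give
$$\mathbb E[\alpha\wedge1]\le\eta+\Big(\iint_{|x-y|<2\epsilon}\bar\Gamma\,d\sigma\,d\sigma\Big)^{1/2}.$$
Let $\epsilon\to0$ and then $\eta\to0$. This shows that $\alpha=0$ almost surely.

**Positivity.** Suppose $\sigma(E)>0$ and take $f=\mathbf 1_E$ in §4.4. Then $D(E)\ge Z$ and $\mathbb EZ\ge c_\eta\sigma(E)$. So $\mathbb P(D(E)>0)>0$.

Apply Gram–Schmidt to the countable family $X(\mathbf 1_Q)$, where $Q$ ranges over all cells. This gives independent standard normal variables $\xi_i=X(\phi_i)$, with $\phi_i$ bounded, and finite expansions $\bar X_k=\sum_ia_{k,i}\xi_i$. The function $a_{k,i}$ is a cell average of $K\phi_i$, so for each $i$ it is bounded uniformly in $k$.

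Changing finitely many $\xi_i$ therefore multiplies $\bar\mu_k(E)$ by a factor bounded above and below, uniformly in $k$. Along a subsequence for which $\bar\mu_k(E)\to D(E)$ almost surely, the event $\{\liminf\bar\mu_k(E)>0\}$ is thus a tail event. By Kolmogorov's zero–one law it has probability one. This completes the proof of Theorem 1. ∎

## 5. The corollaries and sharpness

We return to the normalisation of §1.

**Proof of Corollary 2.** The first limit follows from $p(t,0)=\sqrt{2/(\pi t)}$.

For the second we may assume $f\ge0$. Put
$$z_n(x)=\frac{\gamma_cK_n(x,x)-X_n(x)}{\sqrt{t_n}},\qquad F_n(a)=\sqrt{t_n}\int fe^{az_n}\,dM_n^{\gamma_c}.$$
We have
$$e^{az_n(x)}M_n^{\gamma_c}(dx)=e^{a^2K_n(x,x)/(2t_n)}\,M_n^{\gamma_c-a/\sqrt{t_n}}(dx),$$
and $K_n(x,x)/t_n\to1$ uniformly. By Theorem 1, for each $a\in\mathbb R$,
$$F_n(a)\longrightarrow2e^{a^2/2}\,\mathbb E[(a+\mathcal N)_+]\,D(f)\quad\text{in probability}.$$
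The right side has derivative $D(f)$ at $a=0$. Since $F_n$ is convex, $F_n'(0)$ lies between its left and right difference quotients. Hence $F_n'(0)\to D(f)$ in probability, which is the second limit.

For the last claim, let $\gamma_j\uparrow\gamma_c$. Choose $n_j$ increasing so fast that $(\gamma_c-\gamma_j)\sqrt{t_{n_j}}\to\infty$ and
$$\frac{M^{\gamma_j}_{n_j}(f)-M^{\gamma_j}(f)}{\gamma_c-\gamma_j}\to0\quad\text{in probability}.$$
Then $p(t_{n_j},\gamma_c-\gamma_j)\sim2(\gamma_c-\gamma_j)$, and Theorem 1 applies to $(X_{n_j})$. ∎

**Proof of Corollary 3.** Lebesgue measure on a closed cube satisfies (V). With $z=x/\varepsilon$,
$$\Big|\log^+\frac1{|x-\varepsilon v|}-\log^+\frac1{|x|\vee\varepsilon}\Big|\le\Big|\log\frac{|z-v|}{|z|\vee1}\Big|\le\log(2+|v|)+\log^+\frac1{|z-v|}.$$
The integral of the right side against $(1+|v|)^{-d-\delta}dv$ is bounded uniformly in $z$. The bounded part of the kernel stays bounded under convolution.

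In (a), this gives (A1) for the fields $X_\varepsilon/\gamma_c$, with a constant gauge and $t=\log(1/\varepsilon)$. In (b), the same argument applies with $\theta*\check\theta$ in place of $\theta$, where $\check\theta(x)=\theta(-x)$. In both cases (A2) holds because mollifications converge in $L^1_{\rm loc}$.

The approximation in (b) is coupled, because $\check\theta^\varepsilon*\phi\to\phi$ in $L^2$ and $K\in L^2_{\rm loc}$. Now apply Theorem 1 on each cube, along any sequence $\varepsilon_n\to0$. For (a), recall that convergence in law of the integrals of all compactly supported continuous functions implies convergence in law of the random measures. ∎

Finally, we show that the integral condition on $\rho$ is the right one. Degeneracy beyond this threshold was found by Lacoin [L2]. We include a short version on a tree for completeness.

Let $\vartheta$ be continuous, concave and nondecreasing, with $\vartheta(0)=0$ and $\vartheta(s)/\sqrt s$ eventually nonincreasing. Let $T=\{0,1\}^{\mathbb N}$, with the uniform measure $\sigma$ and $|x-y|=2^{-j}$, where $j$ is the length of the common prefix. Then (V) holds with $d=1$. Put $t_n=n\log2$, and let $X_n$ have covariance $\ell\wedge t_n+\vartheta(\ell\wedge t_n)$. If $\int_1^\infty\vartheta(s)s^{-3/2}ds<\infty$, Theorem 1 gives a positive limit.

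**Proposition 13.** *If $\int_1^\infty\vartheta(s)s^{-3/2}ds=\infty$, then $\sqrt{t_n}\,M_n^{\gamma_c}(T)\to0$ in probability.*

*Proof.* Put $v_k=t_k+\vartheta(t_k)$. Realise $X_n(x)$ as $B^x_{v_n}$, where the Brownian motions $B^x$ split in two at each time $v_k$, $k\ge0$. The process $\int e^{\sqrt2B_v^x-v}\sigma(dx)$ is a nonnegative martingale of mean one. With probability at least $1-e^{-q}$ it never exceeds $e^q$.

During $[v_k,v_{k+1}]$ each particle carries $\sigma$-mass $2^{-k-1}$. So on this event, for such $v$ and all $x$,
$$\sqrt2\,\big(B_v^x-\sqrt2\,v\big)\le q+\log2-\vartheta(t_k).$$
Since $v_{k+1}\le C(1+t_k)$, there are $a,c>0$ such that, on this event, $B_v^x-\sqrt2\,v\le a-c\,\vartheta(v)$ for all $x$ and $v$.

Let $R$ be a three-dimensional Bessel process started from $a$. By Girsanov's theorem, the expectation of $M_n^{\gamma_c}(T)$ on this event is at most
$$\mathbb P(B\le a-c\vartheta\text{ on }[0,v_n])=\mathbb E\Big[\frac a{R_{v_n}};\ R\ge c\vartheta\text{ on }[0,v_n]\Big]\le\frac{Ca}{\sqrt{v_n}}\,\mathbb P(R\ge c\vartheta\text{ on }[0,v_n])^{1/2}.$$
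The last step uses Cauchy–Schwarz and $\mathbb ER_v^{-2}\le C/v$.

By the Dvoretzky–Erdős test [DE], divergence of the integral implies that almost surely $R_v<c\,\vartheta(v)$ for arbitrarily large $v$. So the last probability tends to zero. Since $v_n\ge t_n$ and $q$ is arbitrary, the claim follows. ∎
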